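\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Mult}{\mathrm{Mult}}

\title{On orthonormal bases and the Banach geometry of section rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We determine the $L^p$-geometry of the section ring of a positive line bundle over a projective manifold, up to constants independent of the degree.

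More precisely, we construct in every degree an orthonormal basis whose elements are exponentially concentrated near two points each, and we show that one point is not enough. This basis is equivalent to the standard basis of $\ell^p$ for all $p\in[1,\infty]$ at once. It follows that the spaces of holomorphic sections always have uniformly bounded orthonormal bases, which Bourgain had proved for the projective line and plane. We also obtain a normal form for the multiplication. The proof is an induction on the degree, based on the syzygies of uniformly transverse sections.

\tableofcontents

\section{Introduction}

Besides its product, the section ring of a polarized manifold carries several natural norms. Finski \cite{Fi} showed that these structures are closely linked: after a normalization, the multiplication is asymptotically a metric quotient map for the $L^2$-norms. The same holds for the $L^\infty$-norms and, up to a bounded factor, for the $L^1$-norms, if the tensor product is given the injective and the projective norm respectively. These are the rules obeyed by the sequence spaces $\ell^2$, $\ell^\infty$ and $\ell^1$.

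We prove here that the graded pieces of the ring \emph{are} these sequence spaces, in a single orthonormal basis and with constants independent of the degree.

Let $X$ be a connected complex projective manifold of dimension $n\geq 1$. Let $L$ be an ample line bundle on $X$ with a smooth positive metric $h^L$. We put
\[
R(X,L):=\bigoplus_{k\geq1}H^0(X,L^k),\qquad N_k:=\dim H^0(X,L^k),\qquad \omega:=c_1(L,h^L).
\]
Distances on $X$ are measured with the K\"ahler form $\omega$. For $p\in[1,\infty]$, let $\|\cdot\|_{L^p}$ be the $L^p$-norm on sections of $L^k$ defined by $h^L$ and $dv_X:=\omega^n/n!$. In this introduction, orthonormality refers to $\|\cdot\|_{L^2}$.

A section of unit $L^2$-norm can be concentrated in a ball of radius about $k^{-1/2}$, where it has a peak of height about $k^{n/2}$. Our main result, proved in Section \ref{s:tree}, gives complete orthonormal systems of sections with two such peaks.

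\begin{thm}\label{t:main}
There are $C,c>0$ such that for any $k\geq1$, there are an orthonormal basis $e^k_1,\dots,e^k_{N_k}$ of $H^0(X,L^k)$ and points $x_i,y_i\in X$, $1\leq i\leq N_k$, with
\begin{equation}\label{e:main}
|e_i^k(x)|\leq Ck^{n/2}\Big(e^{-c\sqrt k\dist(x,x_i)}+e^{-c\sqrt k\dist(x,y_i)}\Big),\qquad x\in X.
\end{equation}
Moreover, any ball of radius $k^{-1/2}$ contains $x_i$ or $y_i$ for at most $C$ indices $i$.
\end{thm}

The number of peaks is optimal on every manifold, as we check in Section \ref{s:one}.

\begin{thm}\label{t:one}
Given $C,c>0$, only finitely many of the spaces $H^0(X,L^k)$ have an orthonormal basis satisfying \eqref{e:main} with $x_i=y_i$ for all $i$.
\end{thm}

\begin{rem}
a) The model for Theorem \ref{t:main} is the Wilson basis of Daubechies--Jaffard--Journ\'e \cite{DJJ}, see also \cite{FGW}, viewed in the Bargmann space on $\C$. Its construction relies on translations and a reflection, and its tensor powers have $2^n$ peaks in $\C^n$.

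b) Theorem \ref{t:one} is a version of the Balian--Low theorem. We prove it by a commutator argument of a known type, cf. Battle \cite{Ba} and Hastings--Loring \cite{HL}.
\end{rem}

The first consequence is the announced description of the norms.

\begin{thm}\label{t:lp}
There is $C>0$ such that for any $k\geq1$, $p\in[1,\infty]$ and $a\in\C^{N_k}$, the basis of Theorem \ref{t:main} satisfies
\begin{equation}\label{e:lp}
C^{-1}\|a\|_{\ell^p}\leq k^{\frac np-\frac n2}\Big\|\sum_i a_ie_i^k\Big\|_{L^p}\leq C\|a\|_{\ell^p}.
\end{equation}
In particular, the Banach--Mazur distance from $(H^0(X,L^k),\|\cdot\|_{L^p})$ to $\ell^p_{N_k}$ is bounded independently of $k$ and $p$.
\end{thm}

\begin{rem}
These spaces were known to be uniformly complemented in $L^p$, see Ryll--Wojtaszczyk \cite{RW} for $\PP^n$ and \cite[\S3.2]{Fi} in general. For $X=\PP^1$ and $p=\infty$, the bound on the Banach--Mazur distance is a theorem of Bourgain \cite{Bo2}.
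\end{rem}

The second consequence solves the problem of uniformly bounded bases.

\begin{thm}\label{t:bdd}
There is $C>0$ such that for any $k\geq1$, the space $H^0(X,L^k)$ has an orthonormal basis $f_1^k,\dots,f_{N_k}^k$ with $\|f_j^k\|_{L^\infty}\leq C$ for all $j$.
\end{thm}

\begin{cor}\label{c:ball}
In every dimension, the Hardy space $H^2$ of the unit ball has a uniformly bounded orthonormal basis made of homogeneous polynomials. It can be chosen to be a Schauder basis of $H^p$ for all $1<p<\infty$.
\end{cor}

\begin{rem}
Bourgain constructed uniformly bounded orthonormal bases for the Fubini--Study metric on $\PP^1$ in \cite{Bo1} and on $\PP^2$ in \cite{Bo3}. For general $X$, Shiffman \cite{Sh} obtained uniformly bounded orthonormal systems of cardinality at least $\beta N_k$, for some $\beta>0$. Marzo--Ortega-Cerd\`a \cite{MO} reached $(1-\epsilon)N_k$, with a bound depending on $\epsilon$. These works leave open the existence of complete systems in general. We know of no earlier solution, even for $\PP^3$.
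\end{rem}

Finally, we return to the product. Define a matrix $M^{k,l}$, with $N_{k+l}$ rows and $N_kN_l$ columns, by
\begin{equation}\label{e:struct}
e_i^k\cdot e_j^l=\Big(\frac{kl}{k+l}\Big)^{n/2}\sum_{q}M^{k,l}_{q,(i,j)}\,e_q^{k+l}.
\end{equation}
For a matrix $A$, let $\|A\|_S$ be the largest $\ell^1$-norm of its rows and columns. This norm is submultiplicative. By the Schur test, it bounds the norms of $A$ and $A^*$ on every $\ell^p$.

\begin{thm}\label{t:mult}
There is $C>0$ such that for all $k,l$ large enough, there is a unitary matrix $U$ of size $N_kN_l$ with
\[
\|U\|_S\leq C,\qquad \big\|M^{k,l}-\Pi U\big\|_S\leq C\Big(\frac1k+\frac1l\Big),
\]
where $\Pi$ is the projection onto the first $N_{k+l}$ coordinates.
\end{thm}

Thus one change of basis, bounded for all $L^p$-norms, makes the multiplication asymptotically a coordinate projection. This uses an estimate from \cite{Fi}, where the multiplication is studied modulo its kernel.

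We now describe the proof of Theorem \ref{t:main} and the origin of its tools. Call a space \emph{atomic} if it has an orthonormal basis of vectors with one peak. By Theorem \ref{t:one}, $H^0(X,L^k)$ is not atomic. We use the product to move the obstruction to lower degrees.

Fix a large integer $J$, and let $m$ be about $k/J$. The work of Donaldson \cite{Do} and Auroux \cite{Au} gives $n$ sections of $L^m$ which vanish simultaneously, and uniformly transversally, on a finite set. The jets of order less than $J$ along this set form an atomic direct summand of $H^0(X,L^k)$. Its complement has a resolution by $O(J^{n-1})$ spaces of sections of degree $O(k/J)$. We show that the resolution is exact with uniform bounds, by the method of H\"ormander \cite{Ho}. The essential point is that its total dimension is only $O(k^n/J)$.

A direct iteration would lose a constant at each of about $\log k$ steps. We avoid this by a telescoping sum over a tree, in the spirit of Pe{\l}czy\'nski's decomposition method \cite{Pe}. Finite-dimensional forms of that method appear in \cite{BDGJN} and \cite{Bo2}. The telescoping requires $O(k^n/J)$ auxiliary coordinates, which we borrow from the space of jets. Each resulting basis vector involves only a vertex of the tree and the family of its children, and this accounts for the two peaks.

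The article is arranged as follows. Section \ref{s:local} sets up a calculus of localized operators. Section \ref{s:descent} carries out one step of the descent in degree. Section \ref{s:bases} proves Theorems \ref{t:main} and \ref{t:one}, and Section \ref{s:appl} deduces the other results. Appendix \ref{s:app} contains a lemma on matrices.

\medskip
\noindent\textbf{Notation.} We put $\mu_k:=k^ndv_X$, and write $H_k$ for the space $H^0(X,L^k)$ with the norm of $L^2(\mu_k)$. Positive constants $C_0,c_0$ depend only on $(X,L,h^L)$, while $C,c$ may also depend on $J$ once it has been introduced. All of them may change from line to line. We write $B(x,r)$ for balls in $X$, and $[a]:=\{0,\dots,a-1\}$.

\section{Bergman kernel and localized operators}\label{s:local}

This section provides the language in which the construction is carried out. We recall three classical estimates in Section \ref{s:class}, and use them in Section \ref{s:calc} to study spaces whose projectors decay exponentially.

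\subsection{Three classical estimates}\label{s:class}

Let $P_k$ be the orthogonal projector onto $H_k$, and let $P_k(x,y)$ be its kernel with respect to $\mu_k$. By Ma--Marinescu \cite[Theorem 1]{MM2},
\begin{equation}\label{e:berg}
|P_k(x,y)|\leq C_0e^{-c_0\sqrt k\dist(x,y)}.
\end{equation}
After enlarging $C_0$, this holds for all $k\geq1$.

For each $x\in X$, choose holomorphic coordinates $\zeta$ centered at $x$ and isometric at $x$, and a holomorphic frame $\sigma_x$ of $L$ with $\log|\sigma_x|=O(|\zeta|^2)$. We take them on a ball of fixed radius, with all bounds uniform in $x$. In the \emph{rescaled coordinates} $\sqrt k\zeta$, the form $k\omega$ and the function $\log|\sigma_x^k|$ are bounded with their derivatives on bounded sets. The Cauchy estimates therefore give, for $f\in H_k$ and $j\leq2$,
\begin{equation}\label{e:cauchy}
|\nabla^jf(x)|_{k\omega}\leq C_0\|f\|_{L^2(B(x,k^{-1/2}),\,\mu_k)}.
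\end{equation}

The third estimate is H\"ormander's, see \cite[Chapter VIII]{De}. For $k$ large and $q\geq1$, any smooth $\dbar$-closed $(0,q)$-form $g$ with values in $L^k$ can be written as
\begin{equation}\label{e:horm}
g=\dbar u,\qquad \|u\|\leq C_0\|g\|,
\end{equation}
where $u$ is smooth and the $L^2$-norms are defined by $k\omega$ and $\mu_k$.

\subsection{Local spaces and atomic spaces}\label{s:calc}

By a \emph{space over $X$} we mean a finite disjoint union $\Omega$ of pieces of two kinds. The first kind is a copy of $X$, with a measure $\mu_m$ and the line bundle $L^m$. The second is a finite set with a map to $X$, not necessarily injective, endowed with the counting measure and the trivial line bundle. We write $L^2(\Omega)$ for the space of square integrable sections. The distance between two points of such spaces is the distance between their images in $X$.

The following notions apply to families of objects, and the constants are required to be the same for all members of the family.

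\begin{defn}
Let $k\geq1$.

a) The space $\Omega$ has \emph{bounded density} at level $k$ if the part of $\Omega$ over any ball of radius $k^{-1/2}$ has measure at most $C$.

b) An operator $A:L^2(\Omega)\to L^2(\Omega')$, where $\Omega,\Omega'$ have bounded density, is \emph{$k$-local} if it has a kernel with $|A(a,b)|\leq Ce^{-c\sqrt k\dist(a,b)}$.

c) A finite-dimensional subspace $E\subset L^2(\Omega)$ is $k$-local if its orthogonal projector $P_E$ is. A map $A:E\to F$ between $k$-local spaces is $k$-local if $AP_E$ is. We write $E\simeq F$ if there is a $k$-local unitary map from $E$ onto $F$.

d) A $k$-local space $E$ is \emph{atomic} if $E\simeq\ell^2(W)$ for a finite set $W$ of bounded density. Equivalently, $E$ has an orthonormal basis $(\xi_b)_{b\in W}$ with $|\xi_b(a)|\leq Ce^{-c\sqrt k\dist(a,b)}$.
\end{defn}

These notions do not change when $k$ is multiplied by a factor bounded above and below. We omit $k$ when it is clear. By \eqref{e:berg}, the space $H_k$ is $k$-local.

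A ball of radius $tk^{-1/2}$ is covered by $C_0(1+t)^{2n}$ balls of radius $k^{-1/2}$. Hence, for $\Omega$ of bounded density and any fixed $c>0$,
\begin{equation}\label{e:int}
\sup_{x\in X}\int_\Omega e^{-c\sqrt k\dist(x,a)}\,da\leq C.
\end{equation}
So local operators are uniformly bounded on every $L^p$, and their sums, adjoints and products are local. In particular, $\simeq$ is an equivalence relation. It is compatible with direct sums of a bounded number of spaces, taken over the disjoint union. If a local space is the orthogonal sum of two local subspaces, then it is equivalent to their direct sum in this sense.

The next lemma is a standard fact about kernels with exponential decay, cf. Jaffard \cite{Ja}.

\begin{lem}\label{l:polar}
Let $A:E\to F$ be a local map with $\|Af\|\geq c\|f\|$ for all $f\in E$. Then $A(E)$ and its orthogonal complement in $F$ are local, and $E\simeq A(E)$.
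\end{lem}

\begin{proof}
We may assume that $\|A\|\leq1$. Then $Q:=P_E-A^*AP_E$ is local and $0\leq Q\leq\theta$, for a uniform $\theta\in(0,1)$. We have
\[
(A^*A)^{-1/2}P_E=P_E+\sum_{j\geq1}a_jQ^j,\qquad 0<a_j\leq1.
\]
Since $Q^j=P_EQ^jP_E$ and the columns of $P_E$ are bounded in $L^2$, we get $|Q^j(a,b)|\leq C\theta^j$. The triangle inequality and \eqref{e:int} give a second bound, $|Q^j(a,b)|\leq C_1^je^{-c_1\sqrt k\dist(a,b)}$, with $C_1,c_1$ independent of $j$.

Choose $t\in(0,1)$ with $\theta^{1-t}C_1^t<1$. The geometric mean of the two bounds, with weights $1-t$ and $t$, shows that the series defines a local operator. Thus $U:=A(A^*A)^{-1/2}$ is a local unitary map onto $A(E)$. The two projectors in question are $UU^*$ and $P_F-UU^*$.
\end{proof}

We call a complex of Hilbert spaces \emph{uniformly exact} if every cycle $f$ is the image of some $g$ with $\|g\|\leq C\|f\|$.

\begin{lem}\label{l:euler}
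Let $0\to E_r\to\dots\to E_0\to0$ be a uniformly exact complex of local spaces and local maps, of bounded length. Then $\bigoplus_{i\text{ even}}E_i\simeq\bigoplus_{i\text{ odd}}E_i$.
\end{lem}

\begin{proof}
Let $\delta$ be the differential. Write $f\in\bigoplus E_i$ as $f_1+f_2$, where $\delta f_1=0$ and $f_2\perp\ker\delta$. Uniform exactness gives $\|f_2\|\leq C\|\delta f\|$. It also gives $f_1=\delta g$ with $\|g\|\leq C\|f_1\|$, so that
\[
\|f_1\|^2=\langle f,\delta g\rangle\leq C\|\delta^*f\|\,\|f_1\|.
\]
As $\delta f\perp\delta^*f$, the local map $\delta+\delta^*$ is bounded below, hence invertible. It exchanges the even and the odd parts, and Lemma \ref{l:polar} applies.
\end{proof}

We finish by completing $H_k$ to an atomic space of comparable dimension.

\begin{lem}\label{l:sample}
For any $k\geq1$, there are a finite set $\Lambda_k\subset X$ of bounded density, meeting every ball of radius $k^{-1/2}$, and an orthogonal decomposition into $k$-local spaces
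\[
\ell^2(\Lambda_k)=H_k^+\oplus H_k^-,\qquad H_k^+\simeq H_k.
\]
All constants depend only on $(X,L,h^L)$.
\end{lem}

\begin{proof}
Let $\Lambda_k$ be a maximal $\epsilon k^{-1/2}$-separated set, where $0<\epsilon<1$. Identify the fibers of $L^k$ over $\Lambda_k$ isometrically with $\C$. The evaluation map $H_k\to\ell^2(\Lambda_k)$ is local by \eqref{e:berg}.

Let $\lambda(x)$ be a point of $\Lambda_k$ nearest to $x$. For $f\in H_k$, \eqref{e:cauchy} gives
\[
|f(x)|\leq|f(\lambda(x))|+C_0\epsilon\|f\|_{L^2(B(x,2k^{-1/2}),\,\mu_k)},
\]
with $C_0$ independent of $\epsilon$. Taking $L^2(\mu_k)$-norms in $x$, we get $\|f\|\leq C_0\|f\|_{\ell^2(\Lambda_k)}+C_0\epsilon\|f\|$. So the evaluation map is bounded below for a small fixed $\epsilon$, and we apply Lemma \ref{l:polar}.
\end{proof}

\section{Syzygies and descent in the section ring}\label{s:descent}

Here we compare $H_k$, modulo atomic spaces, with spaces of sections of much smaller degree. The comparison is obtained in Section \ref{s:step} from two technical statements, which are proved in Sections \ref{s:trans} and \ref{s:exact}.

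\subsection{One step of the descent}\label{s:step}

The first ingredient is a finite complete intersection with uniform geometry.

\begin{prop}\label{p:trans}
There are $C_0,c_0,r>0$ such that for any large $m$, there is $s\in H^0(X,L^m)^{\oplus n}$ with $|s|\leq C_0$, whose zero set $Z_m$ has the following properties.

a) Distinct points of $Z_m$ are at distance at least $c_0m^{-1/2}$, and every ball of radius $C_0m^{-1/2}$ meets $Z_m$.

b) The points $z\in Z_m$ have pairwise disjoint neighborhoods $U_z\subset B(z,m^{-1/2})$ which $w:=s/\sigma_z^m$ maps biholomorphically onto $\{|w|<r\}\subset\C^n$. In these coordinates, $m\omega$ is within a factor $C_0$ of the Euclidean metric.

c) We have $|s|\geq c_0$ outside the union of the sets $\{|w|<r/4\}\subset U_z$.
\end{prop}

Now fix an integer $J\geq n$. Let $S=\C[w_1,\dots,w_n]$ and $\mathfrak m=(w_1,\dots,w_n)$. The minimal graded free resolution of $S/\mathfrak m^J$ has the form
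\begin{equation}\label{e:res}
0\to S^{b_n}\xrightarrow{\phi_n}\cdots\xrightarrow{\phi_2}S^{b_1}\xrightarrow{\phi_1}S\to S/\mathfrak m^J\to0,\qquad \sum_{i=1}^nb_i\leq2^nJ^{n-1},
\end{equation}
where the entries of $\phi_1$ are forms of degree $J$ and those of $\phi_2,\dots,\phi_n$ are linear forms.

Indeed, $\operatorname{Tor}_i^S(S/\mathfrak m^J,\C)$ is the homology of the Koszul complex $\bigwedge^\bullet\C^n\otimes S/\mathfrak m^J$. For $i\geq1$, exactness of the Koszul complex of $S$ shows that this homology is a quotient of $\bigwedge^i\C^n\otimes S_{J-1}$. So it lies in degree $J+i-1$, and its dimension is at most $\binom niJ^{n-1}$.

For $k\geq1$, put
\begin{equation}\label{e:deg}
m=m(k):=\Big\lfloor\frac k{J+n}\Big\rfloor,\qquad k_i:=k-(J+i-1)m,\quad 1\leq i\leq n.
\end{equation}
We fix $k_*=k_*(J)$ so large that for $k\geq k_*$ we have $m\geq J+n$, and all the statements made for large $m$ apply. Then
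\begin{equation}\label{e:range}
m\leq k_i\leq(n+1)m,\qquad Jm\leq k\leq4Jm.
\end{equation}
Consider the finite set over $X$
\[
Y_k:=Z_m\times\{\alpha\in\N^n:|\alpha|<J\}.
\]
It has bounded density, with a constant depending on $J$. Let $\mathrm{jet}:H_k\to\ell^2(Y_k)$ be the map whose $(z,\alpha)$-component is the coefficient of $w^\alpha$ in the Taylor series of $f/\sigma_z^k$ at $z$.

Substituting $s$ for $w$ in \eqref{e:res}, we obtain a complex
\begin{equation}\label{e:complex}
0\to H_{k_n}^{\oplus b_n}\xrightarrow{\phi_n(s)}\cdots\xrightarrow{\phi_2(s)}H_{k_1}^{\oplus b_1}\xrightarrow{\phi_1(s)}H_k\xrightarrow{\mathrm{jet}}\ell^2(Y_k)\to0.
\end{equation}
Its spaces and maps are $k$-local. This follows from \eqref{e:berg}, \eqref{e:range}, the bound $|s|\leq C_0$ and, for the last map, the Cauchy formula on $U_z$. The second ingredient is the following.

\begin{thm}\label{t:exact}
For fixed $J$, the complexes \eqref{e:complex}, $k\geq k_*$, are uniformly exact.
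\end{thm}

Let $K_k\subset H_k$ be the kernel of $\mathrm{jet}$. With the notation of Lemma \ref{l:sample}, define for a sign $\varepsilon$
\[
G_k^{\varepsilon}:=\bigoplus_{i=1}^n\Big(H_{k_i}^{(-1)^i\varepsilon}\Big)^{\oplus b_i}.
\]

\begin{thm}\label{t:step}
For fixed $J$ and $k\geq k_*$, the space $K_k$ and its orthogonal complement $K_k^\perp$ in $H_k$ are $k$-local, and $K_k^\perp\simeq\ell^2(Y_k)$. Moreover, the following spaces are atomic:
\[
K_k\oplus G_k^+,\qquad H_k^+\oplus G_k^+\oplus\ell^2(Y_k),\qquad H_k^-\oplus G_k^-\oplus\ell^2(Y_k).
\]
\end{thm}

\begin{proof}
By Theorem \ref{t:exact}, the adjoint of $\mathrm{jet}$ is bounded below. Its image is $K_k^\perp$, so the first claim follows from Lemma \ref{l:polar}.

Let $O^\pm$ be the sum of the spaces $(H_{k_i}^\pm)^{\oplus b_i}$ over odd $i$, and let $E^\pm$ be the sum over even $i\geq2$. Then $O^+\oplus O^-$ and $E^+\oplus E^-$ are atomic, and $G_k^\pm=E^\pm\oplus O^\mp$. Lemma \ref{l:euler}, applied to \eqref{e:complex} truncated at $K_k$, gives $K_k\oplus E^+\simeq O^+$. Hence
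\[
K_k\oplus G_k^+\simeq O^+\oplus O^-
\]
is atomic. Since $H_k^+\simeq K_k\oplus\ell^2(Y_k)$, the second space is atomic as well. For the third one, we have $G_k^-\simeq K_k\oplus E^+\oplus E^-$, and therefore
\[
H_k^-\oplus G_k^-\oplus\ell^2(Y_k)\simeq(H_k^-\oplus H_k^+)\oplus(E^+\oplus E^-).\qedhere
\]
\end{proof}

\subsection{Transverse sections, a proof of Proposition \ref{p:trans}}\label{s:trans}

We derive the proposition from quantitative transversality. Throughout this subsection, norms are defined by $m\omega$ and $\mu_m$. The following result is due to Donaldson \cite{Do} for one section, and to Auroux \cite{Au} for sections of a vector bundle twisted by $L^m$.

\begin{thm}[Donaldson, Auroux]\label{t:DA}
There are $C_0,\eta>0$ such that for any large $m$, there is a smooth section $t$ of $\C^n\otimes L^m$ with
\[
|t|+|\nabla t|+|\nabla^2t|\leq C_0,\qquad|\dbar t|\leq C_0m^{-1/2},
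\]
such that $\nabla t$ has a right inverse of norm at most $\eta^{-1}$ wherever $|t|<\eta$.
\end{thm}

It is known that in the K\"ahler case such sections can be made holomorphic, see \cite{Do}. We include the argument.

\begin{proof}[Proof of Proposition \ref{p:trans}]
Put $s:=P_mt$ and $u:=t-s$. By \eqref{e:berg} and \eqref{e:cauchy}, both are bounded in $\mathcal C^2$. Fix $x\in X$, and let $\chi:=e^{-\epsilon\sqrt m\dist(x,\cdot)}$ with $\epsilon>0$ small. Since $P_mu=0$, we have
\[
P_m(\chi u)=(P_m-\chi P_m\chi^{-1})(\chi u).
\]
By \eqref{e:berg} and the Schur test, the operator in parentheses has norm at most $C_0\epsilon$. By \eqref{e:horm}, we also have $\|(1-P_m)(\chi u)\|\leq C_0\|\dbar(\chi u)\|$. Together these give
\[
\|\chi u\|\leq C_0\epsilon\|\chi u\|+C_0\|\chi\dbar t\|.
\]
For a small fixed $\epsilon$, we get $\|\chi u\|\leq C_0m^{-1/2}$. So $u$ tends to zero in $L^2$ on the balls $B(x,m^{-1/2})$, uniformly in $x$. By the Arzel\`a--Ascoli theorem in rescaled coordinates, it tends to zero in $\mathcal C^1$. Consequently, for large $m$, the derivative $\nabla s$ is invertible wherever $|s|<\eta/2$, with inverse of norm at most $2/\eta$.

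Suppose that $|s(x)|<\eta/2$. In the rescaled coordinates at $x$, the map $F:=s/\sigma_x^m$ is holomorphic and uniformly bounded on the unit ball, and $dF(0)^{-1}$ is uniformly bounded. The inverse function theorem gives uniform $\rho\in(0,1/4)$ and $r>0$ with two properties: $F$ is uniformly bi-Lipschitz on the ball of radius $3\rho$, and the image of the ball of radius $\rho$ contains the ball of radius $r$ around $F(0)$.

For $x=z\in Z_m$, let $U_z$ be the part of the ball of radius $\rho$ where $|F|<r$. This gives b) and the separation in a). If $|s(x)|$ is small, then $F$ has a zero at rescaled distance at most $C_0|s(x)|$ from $x$. This gives c).

It remains to prove the second half of a). Fix $\epsilon>0$ such that $\frac{\sqrt{-1}}{2\pi}\epsilon\,\partial\dbar|\zeta|^2\leq\omega/2$ in all our charts. Let $R$ be a large constant. Suppose that $s$ has no zero in $\{|\zeta|\leq2Rm^{-1/2}\}$, where $m$ is large enough for this ball to lie in the chart. By b) and c), we have $c_0\leq|s|\leq C_0$ on $\{|\zeta|\leq Rm^{-1/2}\}$.

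If $\epsilon R^2>2\log(C_0/c_0)$, then $\log|s|^2+\epsilon m|\zeta|^2$ has an interior minimum on this smaller ball. Let $[s]$ be the map to $\PP^{n-1}$ defined there by $s$. At the minimum,
\[
[s]^*\omega_{FS}=m\omega+\frac{\sqrt{-1}}{2\pi}\partial\dbar\log|s|^2\geq\frac m2\,\omega.
\]
This is impossible, because the left-hand side has rank at most $n-1$.
\end{proof}

\subsection{Division with uniform bounds, a proof of Theorem \ref{t:exact}}\label{s:exact}

We first divide by a smooth section which is holomorphic near $Z_m$, and then correct it by solving $\dbar$-equations. Norms are again defined by $m\omega$ and $\mu_m$. By \eqref{e:range}, this changes the norms in \eqref{e:complex} only by factors bounded in terms of $J$.

Put $k_0:=k$ and $b_0:=1$. Let $\mathcal F_i:=(L^{k_i})^{\oplus b_i}$ for $0\leq i\leq n$, and $\mathcal F_i:=0$ for other $i$. Write $\phi$ for the holomorphic bundle maps $\phi_i(s):\mathcal F_i\to\mathcal F_{i-1}$.

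Evaluated at any $w\neq0$, the matrices in \eqref{e:res} form an exact complex of vector spaces. In particular, they have constant rank on $\C^n\setminus\{0\}$. Over $X\setminus Z_m$, let $\tau:\mathcal F_i\to\mathcal F_{i+1}$ be the pointwise Moore--Penrose inverse of $\phi$. Then
\begin{equation}\label{e:tau}
\phi\tau g=g\qquad\text{whenever }\phi g=0.
\end{equation}
In a unitary frame of $L$, the matrix of $\tau$ is a fixed smooth function of $s\in\C^n\setminus\{0\}$. By Proposition \ref{p:trans} c) and \eqref{e:cauchy}, we have $|\tau|+|\dbar\tau|\leq C$ outside the sets $\{|w|<r/4\}$.

\begin{proof}[Proof of Theorem \ref{t:exact}]
Let $f$ be a cycle of \eqref{e:complex} in degree $i$, where $\ell^2(Y_k)$ is placed in degree $-1$.

\emph{Step 1.} We construct a smooth section $g_0$ of $\mathcal F_{i+1}$ which is holomorphic on the sets $\{|w|<r/3\}$, is mapped to $f$, and satisfies
\begin{equation}\label{e:g0}
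\|g_0\|+\|\dbar g_0\|\leq C\|f\|.
\end{equation}
Let $\chi_z$ be a fixed smooth function of $w$ on $U_z$, equal to $1$ for $|w|\leq r/3$ and supported in $\{|w|<r/2\}$. Note that the norms of the frames $\sigma_z^{k_j}$ are bounded above and below on $U_z$. For $i=-1$, we take
\[
g_0:=\sum_{z,\alpha}f(z,\alpha)\,\chi_zw^\alpha\sigma_z^k.
\]

Now let $i\geq0$. In the coordinates $w$ and the frames $\sigma_z^{k_j}$, our complex over $U_z$ is the complex \eqref{e:res} with coefficients holomorphic on $\{|w|<r\}$. It does not depend on $z$ or $k$. It is exact, by flatness of analytic local rings over $S$ and Cartan's Theorem B. The open mapping theorem for Fr\'echet spaces then gives a holomorphic section $g_z$ on $U_z$ with
\[
\phi g_z=f,\qquad\sup_{|w|\leq r/2}|g_z|\leq C\|f\|_{L^2(U_z)}.
\]
Put $g_0:=\sum_z\chi_zg_z+(1-\sum_z\chi_z)\tau f$. Then $\phi g_0=f$ by \eqref{e:tau}. The bound \eqref{e:g0} holds because $f$ and the $g_z$ are holomorphic and the $U_z$ are disjoint.

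\emph{Step 2.} For $q\geq0$, define $g_{q+1}:=\tau\dbar g_q$. This is a smooth $(0,q+1)$-form with values in $\mathcal F_{i+q+2}$, and it vanishes on the sets $\{|w|<r/3\}$. We have $\phi\dbar g_0=0$, so \eqref{e:tau} gives by induction
\[
\phi g_{q+1}=\dbar g_q,\qquad\phi\dbar g_{q+1}=0,\qquad\dbar g_{q+1}=\dbar\tau\wedge\dbar g_q.
\]
Hence $\|g_q\|+\|\dbar g_q\|\leq C\|f\|$ for all $q$. Also, $g_q=0$ for $q>n$.

\emph{Step 3.} Put $u_q:=0$ for $q\geq n$. By descending induction on $q\geq0$, we find smooth $(0,q)$-forms $u_q$ with values in $\mathcal F_{i+q+2}$ such that
\[
\dbar u_q=g_{q+1}-\phi u_{q+1},\qquad\|u_q\|\leq C\|f\|.
\]
This is possible by \eqref{e:horm} and \eqref{e:range}, since
\[
\dbar(g_{q+1}-\phi u_{q+1})=\phi g_{q+2}-\phi(g_{q+2}-\phi u_{q+2})=0.
\]
The same computation shows that $g:=g_0-\phi u_0$ is holomorphic, and we have $\|g\|\leq C\|f\|$.

If $i\geq0$, then $\phi g=f$. If $i=-1$, then near each $z\in Z_m$ the section $g_0-g=\phi_1(s)u_0$ is holomorphic and is $O(|w|^J)$. Hence $\mathrm{jet}(g)=f$.
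\end{proof}

\section{Orthonormal bases of peak sections}\label{s:bases}

We now iterate the descent. Section \ref{s:tree} proves Theorem \ref{t:main} modulo a packing statement, which is established in Section \ref{s:pack}. Section \ref{s:one} shows that the result is optimal.

\subsection{Telescoping along a tree, a proof of Theorem \ref{t:main}}\label{s:tree}

Let $J\geq2(2n+2)^n$ and $k\geq k_*(J)$. We define a rooted tree in which every vertex $v$ has a degree $k(v)$ and a sign $\varepsilon(v)$. The root $o$ has degree $k$ and sign $+$. A vertex of degree less than $k_*$ is a leaf. Any other vertex $v$ is called \emph{internal}. For each $i=1,\dots,n$, it has $b_i$ children of degree $k(v)_i$, as in \eqref{e:deg}, and of sign $(-1)^{i+1}\varepsilon(v)$.

We write $u\prec v$ if $u$ is a child of $v$. By \eqref{e:res} and \eqref{e:range},
\[
\sum_{u\prec v}k(u)^n\leq2^nJ^{n-1}\Big(\frac{(n+1)k(v)}J\Big)^n=\frac{(2n+2)^n}J\,k(v)^n\leq\frac12k(v)^n.
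\]
So the tree is finite, and
\begin{equation}\label{e:total}
\sum_{v\neq o}k(v)^n\leq\frac{2(2n+2)^n}J\,k^n.
\end{equation}

For each $v\neq o$, take a separate copy $\Lambda(v)$ of $\Lambda_{k(v)}$, and write
\[
\ell^2(\Lambda(v))=F_v\oplus F_v',\qquad F_v:=H_{k(v)}^{\varepsilon(v)},\qquad F_v':=H_{k(v)}^{-\varepsilon(v)}.
\]
At the root, put $F_o:=K_k$. Let $Y(v)$ be a separate copy of $Y_{k(v)}$ if $v\neq o$ is internal, and the empty set otherwise. Define
\[
V_v:=Y(v)\sqcup\bigsqcup_{u\prec v}\Lambda(u),\qquad V:=\bigsqcup_vV_v,\qquad
E_v:=F_v\oplus\ell^2(Y(v))\oplus\bigoplus_{u\prec v}F_u'.
\]
Regrouping the summands gives an orthogonal decomposition
\begin{equation}\label{e:tele}
K_k\oplus\ell^2(V)=\bigoplus_vE_v.
\end{equation}

\begin{lem}\label{l:atomic}
Each $E_v$ is atomic at level $k(v)$, with constants independent of $v$ and $k$.
\end{lem}

\begin{proof}
If $v$ is internal, our choice of signs gives $\bigoplus_{u\prec v}F_u'=G_{k(v)}^{\varepsilon(v)}$. So $E_v$ is one of the three spaces in Theorem \ref{t:step}. If $v$ is a leaf, then $k(v)$ and $\dim E_v$ are bounded. Any orthonormal basis of $E_v$, with arbitrary centers, is then suitable.
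\end{proof}

The auxiliary space $\ell^2(V)$ has to be placed inside $K_k^\perp\simeq\ell^2(Y_k)$ without scattering the peaks. The next statement does this.

\begin{prop}\label{p:pack}
If $J$ is large enough, then for any $k\geq k_*(J)$ there is an injection $\iota:V\to Y_k$ such that for any internal vertex $v$ and any $a,a'\in V_v$,
\begin{equation}\label{e:pack}
\sqrt k\dist(\iota a,\iota a')\leq C\big(1+\sqrt{k(v)}\dist(a,a')\big).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $J$ as in Proposition \ref{p:pack}. The finitely many degrees $k<k_*$ are handled by enlarging $C$, so let $k\geq k_*$. Let $U:\ell^2(Y_k)\to K_k^\perp$ be the local unitary map given by Theorem \ref{t:step}. Then
\[
\mathcal I:=\mathrm{Id}\oplus U\iota_*:K_k\oplus\ell^2(V)\to H_k
\]
is an isometry. The orthogonal complement of its image has the orthonormal basis $U\delta_y$, $y\in Y_k\setminus\iota(V)$. These sections satisfy $|U\delta_y(x)|\leq Ce^{-c\sqrt k\dist(x,y)}$, and we take both of their centers at $y$.

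For each vertex $v$, let $(\xi_b)_{b\in W_v}$ be the basis of $E_v$ given by Lemma \ref{l:atomic}. By \eqref{e:tele}, the sections $\mathcal I\xi_b$ complete the previous ones to an orthonormal basis of $H_k$. It remains to locate their peaks.

Let $v$ be internal and $a_0\in V_v$. Suppose that $\xi\in\ell^2(V_v)$ satisfies $|\xi(a)|\leq Ce^{-c\sqrt{k(v)}\dist(a,a_0)}$. By \eqref{e:pack} and \eqref{e:int}, there is a uniform $c'>0$ with
\begin{equation}\label{e:push}
|U\iota_*\xi(x)|\leq C\sum_{a\in V_v}e^{-c\sqrt k\dist(x,\iota a)-c\sqrt{k(v)}\dist(a,a_0)}\leq Ce^{-c'\sqrt k\dist(x,\iota a_0)}.
\end{equation}
For any vertex $v$ and $b\in W_v$, write $\xi_b=\xi_b'+\xi_b''$, where $\xi_b'\in F_v$ and $\xi_b''\in\ell^2(V_v)$. We treat the two terms separately.

If $v=o$, then $\xi_b'$ is a section of $L^k$ bounded by $Ce^{-c\sqrt k\dist(\cdot,b)}$, and we let $x_b$ be the image of $b$ in $X$. Otherwise, $\xi_b'$ is supported in $\Lambda(v)\subset V_{\hat v}$, where $\hat v$ is the parent of $v$. The degrees $k(v)$ and $k(\hat v)$ are comparable by \eqref{e:range}. Let $a'(b)$ be a point of $\Lambda(v)$ nearest to $b$. It lies within $k(v)^{-1/2}$ of $b$, so \eqref{e:push} applies at the vertex $\hat v$. We let $x_b$ be the image of $\iota a'(b)$ in $X$.

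If $v$ is a leaf, then $\xi_b''=0$, and we put $y_b:=x_b$. Otherwise, let $a''(b)$ be a point of $V_v$ nearest to $b$. It lies within $Ck(v)^{-1/2}$ of $b$, since $V_v$ contains a set $\Lambda(u)$ with $u\prec v$. So \eqref{e:push} applies again, and we let $y_b$ be the image of $\iota a''(b)$ in $X$.

In all cases,
\[
|\mathcal I\xi_b(x)|\leq C\Big(e^{-c\sqrt k\dist(x,x_b)}+e^{-c\sqrt k\dist(x,y_b)}\Big).
\]
Multiplying the basis by $k^{n/2}$ makes it orthonormal for $dv_X$ and gives \eqref{e:main}.

Finally, each $W_v$ has bounded density at level $k(v)$. So the maps $b\mapsto a'(b)$ and $b\mapsto a''(b)$, with values in $V$, have fibers of bounded cardinality. The map $\iota$ is injective, and $Y_k$ and $W_o$ have bounded density at level $k$. This proves the last assertion of the theorem.
\end{proof}

\subsection{Folding and packing, a proof of Proposition \ref{p:pack}}\label{s:pack}

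We embed each $V_v$ in a discrete cube, and pack these cubes in a large cube inside $Y_k$. It is important here that the constants $C_0,c_0$ do not depend on $J$.

\begin{lem}\label{l:fold}
Let $m,D\geq1$. Let $V'$ be a finite set over $X$ with at most $D$ elements over any ball of radius $m^{-1/2}$. Then there are a power of two $A$, with $A^{2n}\leq C_0Dm^n$, and an injection $\beta:V'\to[A]^{2n}$ such that
\[
|\beta(a)-\beta(a')|\leq C_0D^{\frac1{2n}}\big(1+\sqrt m\dist(a,a')\big).
\]
\end{lem}

\begin{proof}
Fix a smooth triangulation of $X$. Send its vertices to points of $(0,1)^{2n}$ in general position, and extend affinely over the simplices. This gives a Lipschitz map $\Phi:X\to(0,1)^{2n}$ which is bi-Lipschitz on each simplex.

Let $A_1$ be the least power of two with $A_1\geq\sqrt m$. The preimage under $\Phi$ of a cube of side $1/A_1$ meets each simplex in a set of diameter at most $C_0m^{-1/2}$. So the map $a\mapsto\lfloor A_1\Phi(a)\rfloor$ from $V'$ to $[A_1]^{2n}$ has fibers of cardinality at most $C_0D$.

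Let $A_2$ be the least power of two with $A_2^{2n}\geq C_0D$. Label the elements of each fiber by distinct $\lambda(a)\in[A_2]^{2n}$. Then $A:=A_1A_2$ and $\beta(a):=A_2\lfloor A_1\Phi(a)\rfloor+\lambda(a)$ have the required properties.
\end{proof}

\begin{lem}\label{l:cube}
For $k\geq k_*(J)$, there are a power of two $B$, with $B^{2n}\geq c_0k^n$, and an injection $\gamma:[B]^{2n}\to Y_k$ such that
\[
\sqrt k\dist(\gamma(\nu),\gamma(\nu'))\leq C(1+|\nu-\nu'|).
\]
\end{lem}

\begin{proof}
Let $m=m(k)$. By Proposition \ref{p:trans} a), every ball of radius $Rm^{-1/2}$ meets $Z_m$, for some $R$ independent of $J$. A fixed coordinate cube in $X$ contains a grid indexed by $[B_1]^{2n}$, where $B_1\geq c_0\sqrt m$ is a power of two, whose points are more than $2Rm^{-1/2}$ apart and whose neighboring points are at most $C_0m^{-1/2}$ apart. Choose a point $z(\nu_1)\in Z_m$ within $Rm^{-1/2}$ of the grid point with index $\nu_1$. These points are distinct.

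There are $\binom{J+n-1}n\geq J^n/n!$ multi-indices with $|\alpha|<J$. So we can choose distinct ones $\alpha(\nu_2)$, $\nu_2\in[B_2]^{2n}$, where $B_2$ is a power of two with $B_2^{2n}\geq c_0J^n$. Put $B:=B_1B_2$ and
\[
\gamma(B_2\nu_1+\nu_2):=(z(\nu_1),\alpha(\nu_2)).
\]
Both estimates follow from $k\leq4Jm$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:pack}]
Let $v$ be internal, and put $m_v:=m(k(v))\leq k(v)/J$. Consider a ball of radius $m_v^{-1/2}$. By \eqref{e:range}, each $\Lambda(u)$ with $u\prec v$ has at most $C_0$ elements over it. By Proposition \ref{p:trans} a), the set $Y(v)$ has at most $C_0J^n$ elements over it.

Recall that $v$ has at most $2^nJ^{n-1}$ children, and that $Y(o)$ is empty. Thus Lemma \ref{l:fold} applies to $V_v$, with $D=C_0J^{n-1}$ if $v=o$ and $D=C_0J^n$ otherwise. It gives injections $\beta_v:V_v\to[A_v]^{2n}$ with
\[
A_o^{2n}\leq C_0k^n/J,\qquad A_v^{2n}\leq C_0k(v)^n\quad\text{for }v\neq o.
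\]
By \eqref{e:total}, we have $\sum_vA_v^{2n}\leq C_0k^n/J$. For $J$ large enough, this is at most $B^{2n}$, with $B$ as in Lemma \ref{l:cube}.

The cubes $[A_v]^{2n}$ then have disjoint translates inside $[B]^{2n}$. To see this, place them in order of decreasing size as dyadic subcubes. At each stage, the free region is nonempty and is a union of dyadic cubes of the current size. Let $\iota$ be given on $V_v$ by $\beta_v$, followed by the translation and by $\gamma$. The estimates in the two lemmas give \eqref{e:pack}.
\end{proof}

\subsection{The obstruction to a single peak, a proof of Theorem \ref{t:one}}\label{s:one}

We show that a basis with single peaks would make Toeplitz operators too nearly commutative. For a smooth real function $f$, let $T_f:=P_kfP_k$, acting on $H_k$. We use two standard facts, see \cite{BMS} and \cite[Chapters 4 and 7]{MM1}: for a constant $\kappa\neq0$,
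\begin{equation}\label{e:toep}
\big\|k[T_f,T_g]-\kappa T_{\{f,g\}}\big\|=O(k^{-1}),\qquad k^{-n}\Tr(T_f^2)\to\int_Xf^2dv_X.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:one}]
Suppose that such bases $(e_i)$ exist for infinitely many $k$. For a large fixed $R$, each $e_i$ has at least half of its $L^2$-mass in $B(x_i,Rk^{-1/2})$. As $\sum_i|e_i|^2\leq C_0k^n$ by \eqref{e:berg}, the family $(x_i)$ has bounded density.

In this basis, write $T_f=D_f+R_f$, where $D_f$ is diagonal with entries $f(x_i)$. Then
\[
|(R_f)_{ij}|=\Big|\int_X(f-f(x_i))\langle e_j,e_i\rangle\,dv_X\Big|\leq Ck^{-1/2}e^{-c\sqrt k\dist(x_i,x_j)}.
\]
By the Schur test, $\|R_f\|=O(k^{-1/2})$ and $\|[D_g,R_f]\|=O(k^{-1})$.

The trilinear form $\Theta(A_1,A_2,A_3):=\Tr(A_1[A_2,A_3])$ is alternating. Expand $\Theta(T_u,T_f,T_g)$ into eight terms. Those with at least two diagonal arguments vanish. By the two bounds above, the others are $O(N_kk^{-3/2})$. Hence $\Theta(T_u,T_f,T_g)=O(k^{n-3/2})$.

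Now choose $f,g$ with $u:=\{f,g\}\not\equiv0$. By \eqref{e:toep}, $k^{1-n}\Theta(T_u,T_f,T_g)$ tends to $\kappa\int_Xu^2dv_X\neq0$. This is a contradiction.
\end{proof}

\section{Norms and multiplication in the section ring}\label{s:appl}

In this section we draw the consequences of Theorem \ref{t:main}, first for the graded pieces and then for the product. We extend the norm $\|\cdot\|_S$ to integral operators, replacing the sums over rows and columns by integrals.

\subsection{The $L^p$-norms, proofs of Theorems \ref{t:lp} and \ref{t:bdd}}

Define an isometry $I_k:\C^{N_k}\to L^2(\mu_k)$, with image $H_k$, by $I_ka:=k^{-n/2}\sum_ia_ie_i^k$. Theorem \ref{t:main} and \eqref{e:int} give
\begin{equation}\label{e:schur}
\|I_k\|_S=\|I_k^*\|_S\leq C.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:lp}]
By \eqref{e:schur}, the maps $I_k:\ell^p\to L^p(\mu_k)$ and $I_k^*:L^p(\mu_k)\to\ell^p$ have norm at most $C$ for every $p$. Since $I_k^*I_k=1$, we get
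\[
C^{-1}\|a\|_{\ell^p}\leq\|I_ka\|_{L^p(\mu_k)}\leq C\|a\|_{\ell^p}.
\]
This is \eqref{e:lp}, because $\mu_k=k^ndv_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bdd}]
As in \cite{Sh}, we apply the discrete Fourier transform to peak sections. The sections
\begin{equation}\label{e:dft}
f_j^k:=N_k^{-1/2}\sum_{i=1}^{N_k}e^{2\pi\sqrt{-1}\,ij/N_k}e_i^k,\qquad1\leq j\leq N_k,
\end{equation}
form an orthonormal basis. By \eqref{e:lp}, we have $\|f_j^k\|_{L^\infty}\leq Ck^{n/2}N_k^{-1/2}$. This is bounded, since $N_k\geq c_0k^n$ whenever $N_k\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ball}]
For the disc, take the monomials. For the ball of $\C^{n+1}$, take $\mathcal O(1)$ over $\PP^n$ with the Fubini--Study metric. Sections of $\mathcal O(k)$ are homogeneous polynomials of degree $k$, and their $L^p$-norms are constant multiples of the $L^p$-norms on the sphere. So the constant function and the polynomials \eqref{e:dft}, suitably normalized, form a uniformly bounded orthonormal basis of $H^2$.

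Order this basis by $k$ and then by $j$. Its span is dense in $H^p$, so it suffices to bound the partial sum operators. The projections onto degree $k$ and onto degrees less than $k$ are uniformly bounded, by the theorem of M.~Riesz on each circle orbit. By \eqref{e:lp}, the partial sums within degree $k$ are uniformly conjugate to Fourier partial sums on $\ell^p(\mathbb Z/N_k\mathbb Z)$. For $1<p<\infty$, these are uniformly bounded by the theorems of M.~Riesz and Marcinkiewicz, see \cite[Chapters VII and X]{Zy}.
\end{proof}

\subsection{A normal form for the product, a proof of Theorem \ref{t:mult}}

We combine our bases with an estimate of Finski \cite[\S3.3]{Fi} on the kernel of his multiplicative defect operator. In our normalization, it states that for $k,l$ large enough,
\begin{equation}\label{e:finski}
\sup_{x\in X}\int_X\big|P_k(x,y)P_l(x,y)-P_{k+l}(x,y)\big|\,d\mu_{k+l}(y)\leq C\Big(\frac1k+\frac1l\Big),
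\end{equation}
and likewise with the roles of $x$ and $y$ exchanged.

\begin{proof}[Proof of Theorem \ref{t:mult}]
Extend the multiplication $\Mult:H_k\otimes H_l\to H_{k+l}$ to $L^2(\mu_k\otimes\mu_l)$ by composing it with $P_k\otimes P_l$. Its kernel is $P_k(x,y)P_l(x,y')$. By \eqref{e:berg} and $\max(k,l)\geq(k+l)/2$, we have $\|\Mult\|_S\leq C$. The kernel of $\Mult\circ\Mult^*$ is $P_k(x,y)P_l(x,y)$.

By \eqref{e:struct}, the matrix $M:=M^{k,l}$ equals $I_{k+l}^*\circ\Mult\circ(I_k\otimes I_l)$. So \eqref{e:schur} and \eqref{e:finski} give
\[
\|M\|_S\leq C,\qquad\|MM^*-1\|_S\leq C\Big(\frac1k+\frac1l\Big).
\]
For $k,l$ large, define $W:=(MM^*)^{-1/2}M$ by the binomial series. Then $W$ has orthonormal rows, and $\|W-M\|_S\leq C(1/k+1/l)$. The ratio $N_kN_l/N_{k+l}$ tends to infinity with $\min(k,l)$. Hence Lemma \ref{l:complete} completes $W$ to the required unitary matrix.
\end{proof}

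\appendix
\section{Completion of matrices with orthonormal rows}\label{s:app}

This appendix shows that a small number of orthonormal rows can be completed to a unitary matrix while keeping control of the norm $\|\cdot\|_S$.

\begin{lem}\label{l:complete}
Let $W$ be a $q\times N$ matrix with $WW^*=1$ and $\|W\|_S\leq B$. If $N\geq(2B^2+1)q$, then $W$ consists of the first $q$ rows of a unitary matrix $U$, with $\|U\|_S$ bounded in terms of $B$ only.
\end{lem}

\begin{proof}
The absolute values of the entries of $W$ sum to at most $Bq$. So at most $2B^2q$ columns have $\ell^1$-norm greater than $1/(2B)$. Choose $q$ other columns, and let $E:\C^q\to\C^N$ be the corresponding coordinate inclusion.

The self-adjoint matrix $G:=(WE)^*(WE)$ has norm at most $1/2$ on $\ell^1$, so $\|G\|_S\leq1/2$. Put $D:=(1-G)^{1/2}$. Power series in $G$ show that $D^{-1}$ and $(1+D)^{-1}$ are bounded for $\|\cdot\|_S$. The matrix $V:=(1-W^*W)ED^{-1}$ satisfies
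\[
V^*V=1,\qquad WV=0,\qquad E^*V=D.
\]
It follows that
\[
R_1:=1-(V-W^*)(V-W^*)^*,\qquad R_2:=1-(E+V)(1+D)^{-1}(E+V)^*
\]
are self-adjoint unitary matrices with $R_1V=W^*$ and $R_2E=-V$. Their norms $\|\cdot\|_S$ are bounded in terms of $B$. Thus $W=E^*(-R_2R_1)$, and $U$ is obtained by permuting the rows of $-R_2R_1$.
\end{proof}

\end{document}
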